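\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bimod}{\operatorname{bimod}}

\begin{document}

\title{Bimodules over Cartan MASAs, Noncommutative $L^p$-Spaces, and Szankowski's Theorem}
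\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1984, A.~Szankowski proved that the Schatten class $\Sch_p$ fails the uniform approximation property when $p>80$. We show that it fails this property for every $p\in[1,\infty)$ other than $2$, and so determine all noncommutative $L^p$-spaces which have it. We also give an explicit finitely generated group $G$ such that $L^p(\cL G)$ fails Grothendieck's approximation property, and even the compact approximation property, for all these $p$ simultaneously.

The same group settles the $L^p$ form of the Spectral Theorem for Bimodules. Cameron, Pitts and Zarikian showed that $L^2$-closed bimodules over a Cartan MASA are recovered from their normalizers. We construct a Cartan MASA in a II$_1$ factor $\M$ for which the corresponding statement in $L^p(\M)$ is true only when $p=2$.
\end{abstract}

\maketitle

\section{Background and Preliminaries}

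\subsection{Background}

Our starting point is the tracial case of a theorem of Cameron, Pitts and Zarikian.

\begin{theorem}[{\cite[Theorem~2.5.1]{CPZ}}]\label{cpz}
Let $\D$ be a Cartan MASA in a von Neumann algebra $\M$ with a faithful normal tracial state. A $\D$-bimodule $\cS\subseteq\M$ is closed in $\M$ for the $L^2$-norm if and only if $\cS=\bimod(\supp(\cS))$. In that case the normalizers of $\D$ in $\cS$ span an $L^2$-dense subspace of $\cS$.
\end{theorem}

Here $\supp(\cS)$ is the projection onto the closure of $\cS$ in $L^2(\M)$, and $\bimod(Q)$ consists of the elements of $\M$ in the range of $Q$. The theorem is a substitute for the $\sigma$-weak statement of Muhly, Saito and Solel \cite[Theorem~2.5]{MSS}, and it rests on the convergence of Fourier series in $L^2$. Two questions arise when $2$ is replaced by a nearby exponent $p$. Can an element of $L^p(\M)$ still be approximated by linear combinations of the terms of its Fourier series? More basically, can the identity of $L^p(\M)$ be approximated by finite rank operators of any kind?

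The second question has a long history. A Banach space $X$ has the \emph{approximation property} (respectively, the \emph{compact approximation property}) if its identity is a limit of finite rank (respectively, compact) operators, uniformly on compact sets. It has the \emph{uniform approximation property} if there are $\lambda\geq1$ and $\nu:\bbN\to\bbN$ such that every finite dimensional subspace $E\subseteq X$ is fixed pointwise by an operator on $X$ of norm at most $\lambda$ and rank at most $\nu(\dim E)$. Commutative $L^p$-spaces have the uniform approximation property, by a theorem of Pe\l czy\'nski and Rosenthal \cite{PR}. For matrices the following is known.

\begin{theorem}[Szankowski \cite{Sz}]
The Schatten class $\Sch_p$ fails the uniform approximation property if $p>80$.
\end{theorem}

By duality and ultrapowers, this gives noncommutative $L^p$-spaces without the approximation property for $p>80$ and for $1<p<80/79$; see the survey \cite{PX}. As far as we know, both problems have remained open for the other exponents in $(1,\infty)$. More is known when the approximating maps are required to respect the operator space structure. Lafforgue and de la Salle \cite{LS} showed that for each $p\neq2$, the $L^p$-spaces of suitable lattices of high rank fail the operator space approximation property; see also \cite{dLS,dlS}. Those results rely on completely bounded maps and do not decide the Banach space questions.

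We answer both questions in the negative for every $p\neq2$. Theorem~\ref{noAP} gives one finitely generated group $G$ for which $L^p(\cL G)$ fails the compact approximation property whenever $1\leq p<\infty$ and $p\neq2$. Theorem~\ref{noUAP} extends Szankowski's Theorem to the same range. It follows that $L^p(\N)$ has the uniform approximation property exactly when $p=2$ or $\N$ is subhomogeneous. In Section~\ref{secbim} we construct an element of $C_r^*(G\times G)$ and an element of $\bigcap_{r<2}L^r(\cL(G\times G))$ whose Fourier series have disjoint supports, but which are not orthogonal. This shows that the exponent in Theorem~\ref{cpz} is optimal (Theorem~\ref{noSTB}).

We owe several ideas to earlier work. The use of a telescoping sequence of averaged traces is due to Enflo \cite{En}; see also Davie \cite{Da}. The scheme in Subsection~\ref{secboxes}, in which six root subgroups are enlarged in turn and periodically reordered, is adapted from Oppenheim's proof of Banach property (T) \cite{Op}. That pairings in many variables bring the critical exponent close to $2$ is a lesson of \cite{LS}. The main new point is a choice of ring for which every enlargement can be made one bit at a time, each bit being the center of an extraspecial group of very large order. In such a group the required estimate holds for all bounded operators and all $p\neq2$.

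\subsection{Some General Notation}

For a discrete group $G$, let $\cL G$ be its von Neumann algebra and $\tau$ the canonical trace. We identify $g\in G$ with the corresponding unitary. We write $\norm{f}_p=\tau(|f|^p)^{1/p}$, $\norm{f}_\infty$ for the operator norm, $\ip{f,f'}=\tau(f'^*f)$, and $p'$ for the conjugate exponent. The norms of an element supported on a subgroup may be computed in that subgroup.

We regard $f\in L^1(\cL G)$ as the function $f(g)=\ip{f,g}$ on $G$. Juxtaposition always means the operator product, and $f\circ f'$ is the pointwise product. A \emph{sign} on a finite set $E\subseteq G$ is a function with values $\pm1$ on $E$ and $0$ elsewhere. A product of sets $E_1\cdots E_k$ is \emph{exact} if each of its elements has only one factorization. In that case a product of signs on the $E_i$ is a sign on $E_1\cdots E_k$.

Throughout, $\bbF$ is the field with two elements and $v\cdot w$ is the dot product on $\bbF^N$.

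\subsection{Heisenberg Groups}

Let $V=\bbF^N$, let $Z$ be a finite dimensional vector space over $\bbF$, and let $b:V\times V\to Z$ be bilinear. The group $H(b)$ consists of the $|V|^2|Z|$ elements $\sx(v)\sy(w)\sz(c)$. Here $\sx$, $\sy$, $\sz$ are homomorphisms defined on $V$, $V$, $Z$, the group $\sz(Z)$ is central, and
\[
\sx(v)\sy(w)=\sy(w)\sx(v)\sz(b(v,w)).
\]
For $H=H(b)$ put $H^\circ=\sx(V)\sy(V)$. For $\chi$ in the dual space $Z^*$, define a central projection $e_\chi$ and a linear map $b_\chi:V\to V$ by
\[
e_\chi=|Z|^{-1}\sum_{c\in Z}(-1)^{\chi(c)}\sz(c),\qquad \chi(b(v,w))=(b_\chi v)\cdot w .
\]
The $e_\chi$ sum to $1$, and every linear map $\chi\mapsto b_\chi$ comes from some $b$. We call $b$ \emph{regular} if some $b_\chi$ is invertible.

\begin{lemma}\label{gauss}
Let $F=\sum_{v,w\in V}(-1)^{v\cdot w}\sx(v)\sy(w)$. If $\chi\in Z^*$ and $d=\dim\ker(1+b_\chi)$, then
\[
\norm{Fe_\chi}_r\leq |V|\,2^{-d(1/r-1/2)}\qquad(1\leq r\leq\infty).
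\]
\end{lemma}

\begin{proof}
The elements $q_v=|V|^{-1}\sum_w(-1)^{v\cdot w}\sy(w)$ are mutually orthogonal projections of trace $|V|^{-1}$, and $F=|V|\sum_v\sx(v)q_v$. The commutation relation gives $\sx(v)q_u\sx(v)e_\chi=q_{u+b_\chi v}e_\chi$. Hence
\[
FF^*e_\chi=|V|^2\sum_v q_{(1+b_\chi)v}\,e_\chi .
\]
This is $2^d|V|^2$ times a projection of trace at most $2^{-d}$.
\end{proof}

Let $H_m$ be the extraspecial group obtained from $V=\bbF^m$, $Z=\bbF$ and $b(v,w)=v\cdot w$. Its two projections $e_\chi$ are $e_0=(1+\sz(1))/2$ and $e_1=(1-\sz(1))/2$.

\begin{lemma}\label{twosigns}
If $m$ is even, there are signs $F_0,F_1$ on $H_m^\circ$ such that for $i=0,1$ and $1\leq r\leq2$,
\[
\norm{F_ie_i}_\infty\leq2^m\quad\text{and}\quad \norm{F_ie_{1-i}}_r\leq 2^m\,2^{-m(1/r-1/2)}.
\]
\end{lemma}

\begin{proof}
Since $b_0=0$ and $b_1=1$, the element $F$ of Lemma~\ref{gauss} serves as $F_0$. Put
\[
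f=\sum_v(-1)^{v_1v_2+\dots+v_{m-1}v_m}\sx(v),\qquad g_w=\sx(w)\sy(w),\qquad A=\sum_wg_w .
\]
Then $F_1=fA$ is a sign on $H_m^\circ$. If $s,s'$ are commuting self-adjoint unitaries, $(1+s+s'-ss')/2$ is unitary. Therefore $2^{-m/2}f$ is unitary.

We have $g_wg_u=g_{w+u}\sz(u\cdot w)$. It follows that
\[
A^*Ae_1=\sum_{w,u}g_w^*g_{w+u}e_1=\sum_{u}\sum_w(-1)^{u\cdot w}g_ue_1=2^me_1,
\]
so $\norm{F_1e_1}_\infty=2^m$. It also follows that $2^{-m}Ae_0$ is a projection of trace $2^{-m-1}$, so $\norm{F_1e_0}_r\leq2^{3m/2-m/r}$.
\end{proof}

\subsection{A Group}

Let $\B$ be the algebraic tensor product of copies of $M_2(\bbF)$ indexed by $\bbZ$. For an interval $I\subseteq\bbZ$, let $\B_I$ be the unital subalgebra generated by the copies indexed by $I$. Let
\[
\R=\bigoplus_{j\in\bbZ}\B t^j
\]
be the crossed product of $\B$ by the shift, so that $t\B_It^{-1}=\B_{I+1}$. For $i\neq j$ in $\{1,2,3\}$ and $x\in\R$, let $E_{ij}(x)\in GL_3(\R)$ be the elementary matrix with $x$ in position $(i,j)$. For distinct $i,j,k$, the group $E_{ik}(\R)$ commutes with $E_{ij}(\R)$ and $E_{jk}(\R)$, and
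\begin{equation}\label{steinberg}
E_{ij}(x)E_{jk}(y)=E_{jk}(y)E_{ij}(x)E_{ik}(xy).
\end{equation}
From now on, $G$ denotes the group generated by all the $E_{ij}(x)$.

\begin{lemma}\label{lef}
The group $G$ is finitely generated. For every finite set $\Phi\subseteq G$ there are a finite group $G_0$ and an injection $\pi:\Phi\to G_0$ such that $\pi(gh)=\pi(g)\pi(h)$ whenever $g,h,gh\in\Phi$.
\end{lemma}

\begin{proof}
The ring $\R$ is generated by the finite set $\B_{\{0\}}\cup\{t,t^{-1}\}$, so the first statement follows from \eqref{steinberg}.

For the second, we may assume $1\in\Phi=\Phi^{-1}$. Put $\R_c=\sum_{|j|\leq c}\B_{[-c,c]}t^j$, and choose $c$ so that $\R_c$ contains all entries of elements of $\Phi$. Let $\R'$ be the finite ring defined like $\R$, with $\bbZ/(4c+1)\bbZ$ in place of $\bbZ$. Reducing indices and exponents gives a unital linear injection $\R_{2c}\to\R'$ which preserves products of two elements of $\R_c$. Apply it entrywise and take $G_0=GL_3(\R')$.
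\end{proof}

For subspaces $V,W\subseteq\R$, let $VW$ denote the linear span of the products. For $n\geq1$ put
\[
B_n=\B_{[1,n]}\cong M_{2^n}(\bbF),\qquad B_n^+=\B_{[1,n+1]}t,\qquad B_n^-=\B_{[0,n]}t^{-1},\qquad O_n=B_n^-+B_n+B_n^+ .
\]
These are $B_n$-bimodules, and $1\in O_n\subsetneq O_{n+1}$. The definitions give
\[
B_n^+B_n^-=B_{n+1},\qquad B_n^+B_{n+1}=B_{n+1}^+,\qquad B_{n+1}B_n^-=B_{n+1}^-,
\]
and therefore
\begin{equation}\label{growth}
O_{n+1}=B_n^+O_nB_n^- .
\end{equation}
Also $O_{n+1}^2\subseteq\sum_{|j|\leq2}\B_{[-1,n+3]}t^j$, so
\[
\dim O_{n+1}^2\leq d_n:=4^{n+7}.
\]

\subsection{Boxes}\label{secboxes}

Given six finite sets $V_{ij}\subseteq\R$, a \emph{box} is the product of the sets $E_{ij}(V_{ij})$ in one of the orders
\[
\text{(I)}\quad 12,\ 13,\ 23,\ 21,\ 31,\ 32;\qquad\qquad \text{(II)}\quad 23,\ 13,\ 12,\ 32,\ 31,\ 21.
\]
These products are exact. Indeed, the first three factors parametrize upper unitriangular matrices injectively, the last three do the same for lower unitriangular matrices, and these two groups meet trivially. If the $V_{ij}$ are subspaces and
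\begin{equation}\label{swap}
V_{12}V_{23}\subseteq V_{13},\qquad V_{32}V_{21}\subseteq V_{31},
\end{equation}
then by \eqref{steinberg} the two orders give the same box. In either order, the two neighbors of an interior index $ik$ are $ij$ and $jk$, where $\{i,j,k\}=\{1,2,3\}$.

We define an increasing sequence of boxes. \emph{Stage $n$} begins with
\[
V_{12}=V_{23}=V_{21}=V_{32}=O_n,\qquad V_{13}=V_{31}=O_n^2,
\]
and consists of eight \emph{phases}. Each phase enlarges one interior space $V_{ik}$ to a space $V_{ik}^+$, in the sequence shown in the table.
\[
\begin{array}{c|c|c|l}
\text{phases}&\text{order}&ik&V_{ik}^+\\ \hline
1,\,2&\text{(I)}&23,\ 21&O_{n+1}=B_n^+\,(O_nB_n^-)\\
3,\,4&\text{(I)}&13,\ 31&O_n\,O_{n+1}\\
5,\,6&\text{(II)}&12,\ 32&O_{n+1}=(B_n^+O_n)\,B_n^-\\
7,\,8&\text{(II)}&13,\ 31&O_{n+1}\,O_{n+1}
\end{array}
\]
Condition \eqref{swap} holds after phases 4 and 8. So the changes of order do not change the box, and the last box of stage $n$ is the first box of stage $n+1$. All spaces $V_{ij}$ occurring in stage $n$ are $B_n$-bimodules between $B_n$ and $O_{n+1}^2$. Their dimensions are therefore multiples of $2^n$ between $4^n$ and $d_n$.

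Fix a phase of stage $n$. The table, in which we have used \eqref{growth}, displays $V_{ik}^+$ as a product $V'V''$ of $B_n$-bimodules $V'\subseteq V_{ij}$ and $V''\subseteq V_{jk}$. Let $(\epsilon_{\mu\mu'})$ be matrix units for $B_n$. Since $xy=\sum_\mu(x\epsilon_{\mu1})\epsilon_{11}(\epsilon_{1\mu}y)$, we may choose a basis for a complement of $V_{ik}$ in $V_{ik}^+$ consisting of elements
\[
z_s=x_s\epsilon_{11}y_s,\qquad x_s\in V_{ij},\quad y_s\in V_{jk}.
\]
We call the $z_s$ the \emph{bits} of the phase. Their number is a multiple of $2^n$ and is at most $d_n$. For $W_0\subseteq V_{ik}^+$, let $S(W_0)$ be the box of this phase with $W_0$ in position $ik$.

\begin{lemma}\label{embed}
Fix a phase of stage $n$. Let $Z$ be the span of $\kappa\geq1$ of its bits, let $W\subseteq V_{ik}^+$ be a subspace with $W\cap Z=0$, and let $\emptyset\neq W_0\subseteq W$. Let $b:\bbF^N\times\bbF^N\to Z$ be regular, where $1\leq\kappa N\leq2^n$. Then $H=H(b)$ embeds in $G$ in such a way that there are exact products
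\[
S(W_0)=PH^\circ Q,\qquad S(W_0+Z)=PHQ .
\]
The sets $P$ and $Q$ are exact products, with six factors between them, each contained in an elementary abelian $2$-group of order at most $2^{d_n}$. The last factor of $P$ is a group of order at least $|Z|$ which commutes with $\sz(Z)$.
\end{lemma}

\begin{proof}
Number the given bits $z_1,\dots,z_\kappa$ and write $b=\sum_sb^sz_s$, with scalar bilinear forms $b^s$. Let $f_1,\dots,f_N$ be the standard basis of $\bbF^N$, and choose distinct indices $\mu(s,a)\in\{1,\dots,2^n\}$ for $s\leq\kappa$ and $a\leq N$. Put
\[
x(v)=\sum_{s,a}v_a\,x_s\epsilon_{1,\mu(s,a)}\in V_{ij},\qquad
y(w)=\sum_{s,a}b^s(f_a,w)\,\epsilon_{\mu(s,a),1}y_s\in V_{jk}.
\]
Then $x(v)y(w)=b(v,w)$. Since $b$ is regular, the linear maps $x$ and $y$ are injective.

Suppose $ij$ is the left neighbor of $ik$. By \eqref{steinberg}, the formulas $\sx(v)=E_{ij}(x(v))$, $\sy(w)=E_{jk}(y(w))$ and $\sz(c)=E_{ik}(c)$ embed $H$ in $G$. Write $V_{ij}=U\oplus x(\bbF^N)$ and $V_{jk}=y(\bbF^N)\oplus U'$. Then
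\[
E_{ij}(V_{ij})E_{ik}(W_0+Z)E_{jk}(V_{jk})=E_{ik}(W_0)E_{ij}(U)\,H\,E_{jk}(U')
\]
is exact, and the same identity holds with $W_0$ and $H^\circ$ in place of $W_0+Z$ and $H$. Attaching the other three factors of the box gives $P$ and $Q$. Finally, $\dim U\geq4^n-N\geq\kappa$.

If $jk$ is the left neighbor, construct $x$ and $y$ from the transpose of $b$, put $\sx(v)=E_{jk}(y(v))$ and $\sy(w)=E_{ij}(x(w))$, and argue in the same way.
\end{proof}

\section{Approximation Properties}

In this section $1\leq p<\infty$ and $p\neq2$. We put $\delta=|1/p-1/2|>0$.

\subsection{Averaged Traces}

Let $\Gamma$ be any group. For a nonempty finite set $S\subseteq\Gamma$ and a bounded operator $T$ on $L^p(\cL\Gamma)$, put
\[
\beta_S(T)=\frac1{|S|}\sum_{g\in S}\ip{T(g),g}.
\]

\begin{lemma}\label{onestep}
Let $m$ be even and let $H\subseteq\Gamma$ be a copy of $H_m$. Suppose $S=PH^\circ Q$ and $S'=PHQ$ are exact products of finite sets. Then there is a finite subset $\Delta$ of the unit ball of $L^p(\cL\Gamma)$ such that for every $T$,
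\[
|\beta_S(T)-\beta_{S'}(T)|\leq 2\cdot2^{-m\delta}\max_{u\in\Delta}\norm{T(u)}_p .
\]
\end{lemma}

\begin{proof}
The difference $\beta_S-\beta_{S'}$ is the average of $\beta_{gH^\circ g'}-\beta_{gHg'}$ over $g\in P$ and $g'\in Q$. The map $u\mapsto gug'$ preserves all norms and the pairing, so we may assume $P=Q=\{1\}$. Since $h=he_0+he_1$ and $h\sz(1)=he_0-he_1$,
\begin{align*}
\beta_{H^\circ}(T)-\beta_H(T)&=\frac1{2\cdot4^m}\sum_{h\in H^\circ}\Bigl(\ip{T(h),h}-\ip{T(h\sz(1)),h\sz(1)}\Bigr)\\
&=\frac1{4^m}\sum_{i=0}^1\sum_{h\in H^\circ}\ip{T(he_i),he_{1-i}}.
\end{align*}

Let $\gamma$ range over the characters of $H$ which are trivial on $\sz(1)$. The set $H^\circ$ is a transversal for the abelian quotient $H/\sz(\bbF)$. By orthogonality of characters, every sign $F$ on $H^\circ$ satisfies
\[
\sum_{h\in H^\circ}\ip{T(he_i),he_{1-i}}=\frac1{4^m}\sum_\gamma\ip{T\bigl((\gamma\circ F)e_i\bigr),(\gamma\circ F)e_{1-i}}.
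\]
The map $u\mapsto\gamma\circ u$ is a trace-preserving automorphism of $\cL H$ which fixes $e_0$ and $e_1$. So the norms of $(\gamma\circ F)e_0$ and $(\gamma\circ F)e_1$ do not depend on $\gamma$.

Take $F=F_i$ if $p>2$, and $F=F_{1-i}$ if $p<2$. In both cases Lemma~\ref{twosigns} gives
\[
\norm{Fe_i}_p\norm{Fe_{1-i}}_{p'}\leq4^m2^{-m\delta}.
\]
The result follows from H\"older's inequality, with $\Delta$ the set of normalized vectors $(\gamma\circ F)e_i$.
\end{proof}

Now run through all the stages and phases, adjoining the bits one at a time. This gives boxes $S_0\subseteq S_1\subseteq\cdots$ in $G$ with $|S_{j+1}|=2|S_j|$. If the step from $S_j$ to $S_{j+1}$ belongs to stage $n$, Lemma~\ref{embed} with $\kappa=1$ and $N=2^n$ gives exact products
\begin{equation}\label{chain}
S_j=P_jH_{(j)}^\circ Q_j,\qquad S_{j+1}=P_jH_{(j)}Q_j,\qquad H_{(j)}\cong H_{2^n}.
\end{equation}
The constant in Lemma~\ref{onestep} is then $\eps_j=2\cdot2^{-2^n\delta}$. Stage $n$ has at most $8d_n=8\cdot4^{n+7}$ steps, so
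\begin{equation}\label{summable}
\sum_j\eps_j^{1/2}<\infty .
\end{equation}

\subsection{Failure of Approximation}

\begin{theorem}\label{noAP}
For every $p\in[1,\infty)$ with $p\neq2$, the space $L^p(\cL G)$ fails the compact approximation property. In particular, it fails the approximation property and has no Schauder basis.
\end{theorem}

\begin{proof}
Let $\Delta_j$ be the finite set which Lemma~\ref{onestep} gives for \eqref{chain}. The set
\[
K=\{0\}\cup S_0\cup\bigcup_j\eps_j^{1/2}\Delta_j
\]
is compact in $L^p(\cL G)$. Put $C=1+\sum_j\eps_j^{1/2}$. By telescoping, for every bounded operator $T$ and every $j$,
\[
|\beta_{S_j}(I-T)|\leq C\sup_{u\in K}\norm{u-T(u)}_p .
\]
The Fourier coefficients of an element of $L^1(\cL G)$ vanish at infinity, so $g\to0$ weakly in $L^p(\cL G)$ as $g$ leaves finite sets. If $T$ is compact, then $\norm{T(g)}_p\to0$. Since $|S_j|\to\infty$, we get $\beta_{S_j}(I-T)\to1$. Thus $\sup_{u\in K}\norm{u-T(u)}_p\geq1/C$ for every compact $T$.
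\end{proof}

Let $\Sch_p^N$ denote the $N\times N$ matrices with the Schatten $p$-norm.

\begin{theorem}\label{noUAP}
For every $p\in[1,\infty)$ with $p\neq2$, the Schatten class $\Sch_p$ fails the uniform approximation property. The same is true of every Banach space $X$ which contains a contractively complemented isometric copy of $\Sch_p^N$ for each $N$.
\end{theorem}

\begin{proof}
Suppose $X$ has the property, with data $\lambda$ and $\nu$. These data pass to contractively complemented subspaces. If $G_0$ is a finite group, the regular representation identifies $L^p(\cL G_0)$, up to a scalar factor in the norm, with a subspace of $\Sch_p^{|G_0|}$. The trace-preserving conditional expectation is a contractive projection onto this subspace. So $\lambda$ and $\nu$ work for $L^p(\cL G_0)$ for every finite group $G_0$.

By \eqref{summable}, choose $J$ with $\lambda\sum_{j\geq J}\eps_j\leq1/2$. Put $k=\nu(|S_J|)$, and choose $L>J$ with $k\lambda|S_L|^{-1/2}<1/2$. Apply Lemma~\ref{lef} to a finite set containing $P_j$, $H_{(j)}$, $Q_j$, $P_jH_{(j)}$ and $S_{j+1}$ for all $j<L$. The resulting map $\pi$ carries the decompositions \eqref{chain}, for $j<L$, to decompositions of the same kind in a finite group $G_0$.

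Let $T$ be an operator on $L^p(\cL G_0)$ which fixes each element of $\pi(S_J)$, has norm at most $\lambda$, and has rank at most $k$. Then $\beta_{\pi(S_J)}(T)=1$, so Lemma~\ref{onestep} gives $|\beta_{\pi(S_L)}(T)|\geq1/2$.

On the other hand, an Auerbach basis for the range of $T$ gives $T=\sum_{i=1}^k\ip{\,\cdot\,,v_i}u_i$ with $\norm{u_i}_p\norm{v_i}_{p'}\leq\lambda$. One of $p,p'$ exceeds $2$, and the corresponding norm dominates the $\ell^2$-norm of the Fourier coefficients. The other norm dominates their supremum. By the Cauchy--Schwarz inequality,
\[
|\beta_{\pi(S_L)}(T)|\leq\frac1{|S_L|}\sum_{i=1}^k\sum_{g\in\pi(S_L)}|u_i(g)v_i(g)|\leq k\lambda|S_L|^{-1/2}<\frac12 .
\]
This is a contradiction.
\end{proof}

Recall that a von Neumann algebra is \emph{subhomogeneous} if it is a finite direct sum of matrix algebras over abelian von Neumann algebras. For the standard facts on Haagerup $L^p$-spaces used below, see \cite{PX}.

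\begin{corollary}
Let $\N$ be a von Neumann algebra and $1\leq q<\infty$. Then $L^q(\N)$ has the uniform approximation property if and only if $q=2$ or $\N$ is subhomogeneous.
\end{corollary}

\begin{proof}
In the two stated cases $L^q(\N)$ is isomorphic to a commutative $L^q$-space, and \cite{PR} applies. If $\N$ is not subhomogeneous, then for each $N$ it has a corner $M_N\otimes\N_0$, where $\N_0$ has a faithful normal state. Compression to this corner, followed by the conditional expectation onto $M_N$ given by that state, shows that $\Sch_q^N$ is isometric to a contractively complemented subspace of $L^q(\N)$. Apply Theorem~\ref{noUAP}.
\end{proof}

\section{The Spectral Theorem for Bimodules in $L^p$}\label{secbim}

The proof of Theorem~\ref{noAP} produces a sum of many pairings whose Fourier coefficients cancel. For bimodules, the cancellation must occur within a single pairing. We arrange this using the fact that $(\sigma+\sigma')(\sigma-\sigma')=0$ for $\sigma,\sigma'\in\{\pm1\}$.

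\subsection{Signs on Boxes}

Put $K_n=(4d_n)^3$.

\begin{lemma}\label{flat}
If $E$ is a subset of an elementary abelian $2$-group of order at most $2^d$, where $d\geq1$, then there is a sign $\sigma$ on $E$ with $\norm{\sigma}_\infty\leq(4d|E|)^{1/2}$.
\end{lemma}

\begin{proof}
Choose the values of $\sigma$ independently at random. By Hoeffding's inequality, the Fourier transform of $\sigma$ at a given character exceeds the bound in modulus with probability at most $2e^{-2d}$. There are at most $2^d$ characters, and $2^{d+1}e^{-2d}<1$.
\end{proof}

In particular, every box $S(W_0)$ of stage $n$ carries a sign of norm at most $K_n|S(W_0)|^{1/2}$.

\begin{lemma}\label{moves}
Let $Z$, $\kappa$ and $W_0$ be as in Lemma~\ref{embed}, let $k=|Z|$, and let $m\geq2$ be even with $m\kappa^2\leq2^n$. Put
\[
E=S(W_0),\qquad E'=S(W_0+(Z\setminus\{0\})),\qquad h=(k-1)1_E-1_{E'}.
\]
There are signs $\phi$ and $\psi$ on $E\cup E'$ such that for all $1\leq r\leq2$, with $\rho=2^{-m(1/r-1/2)}$,
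\begin{enumerate}
\item[(a)] $\norm{h\circ\phi}_\infty\leq K_nk|E|^{1/2}$ and $\norm{\phi}_r\leq K_nk\rho|E|^{1/2}$;
\item[(b)] $\norm{\psi}_\infty\leq K_nk^{1/2}|E|^{1/2}$ and $\norm{h\circ\psi}_r\leq K_nk^3\rho|E|^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{embed} twice, with $V=\bbF^{m\kappa}$ and two choices of $b$. In both cases $|E|=|P||Q||V|^2$, and $h$ corresponds to the function $h_0=k1_{H^\circ}-1_H$ of the middle factor. If $F$ is a sign on $H^\circ$, then $kFe_\chi$ is a sign on $H$ which agrees with $F$ on $H^\circ$. Hence
\begin{equation}\label{complement}
h_0\circ(kFe_\chi)=kF(1-e_\chi).
\end{equation}

(a) Give $V$ the structure of a vector space over the field $\bbF_k$ with $k$ elements. Identify $Z^*$ additively with $\bbF_k$, and let $b_\chi$ be multiplication by $\chi$. Then $b$ is regular. The map $1+b_\chi$ is zero for one element $\chi_0$ and is invertible for all the others. For the element $F$ of Lemma~\ref{gauss}, we therefore have
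\[
\norm{F(1-e_{\chi_0})}_\infty\leq|V|,\qquad\norm{Fe_{\chi_0}}_r\leq\rho|V|.
\]
By Lemma~\ref{flat} there are signs $\sigma$ on $P$ and $\sigma'$ on $Q$ with $\norm{\sigma}_\infty\norm{\sigma'}_\infty\leq K_n(|P||Q|)^{1/2}$. Put $\phi=k\sigma Fe_{\chi_0}\sigma'$. By \eqref{complement}, $h\circ\phi=k\sigma F(1-e_{\chi_0})\sigma'$, and (a) follows.

(b) Identify $V$ with $(\bbF^m)^\kappa$ and $Z$ with $\bbF^\kappa$, and let $b(v,w)=(v_s\cdot w_s)_{s\leq\kappa}$. Then $b$ is regular and $H=(H_m)^\kappa$. For $\chi=(\chi_s)\in Z^*$ put $F_\chi=\bigotimes_sF_{\chi_s}$, with $F_0,F_1$ as in Lemma~\ref{twosigns}. This is a sign on $H^\circ$, and
\[
\norm{F_\chi e_\chi}_\infty\leq|V|,\qquad\norm{F_\chi e_{\chi'}}_r\leq\rho|V|\quad(\chi'\neq\chi).
\]
Split a subgroup $C=\{c_\chi:\chi\in Z^*\}$ of order $k$ off the last factor of $P$, so that $P=P'C$ is exact. Choose signs $\sigma$ on $P'$ and $\sigma'$ on $Q$ with $\norm{\sigma}_\infty\norm{\sigma'}_\infty\leq K_n(|P||Q|/k)^{1/2}$. Put
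\[
\psi=k\sigma\Bigl(\sum_\chi c_\chi F_\chi e_\chi\Bigr)\sigma',\qquad\text{so that}\qquad
h\circ\psi=k\sigma\Bigl(\sum_\chi c_\chi F_\chi(1-e_\chi)\Bigr)\sigma'
\]
by \eqref{complement}. Then $\psi$ is a sign on $P'CHQ=E\cup E'$. The projections $e_\chi$ commute with $C$ and $H$, so the first sum is an orthogonal direct sum and has operator norm at most $|V|$. The second sum has $L^r$-norm at most $k^2\rho|V|$, by the triangle inequality. This proves (b).
\end{proof}

Using (a) and then (b), we can control the sizes of the coefficients of two functions independently.

\begin{lemma}\label{link}
In a phase of stage $n$, let $Z_1$ and $Z_2$ be nonzero spaces spanned by bits, and let $W\subseteq V_{ik}^+$ be a subspace such that the sum $W+Z_1+Z_2$ is direct. Suppose $k=|Z_1|\geq l=|Z_2|$, and let $m\geq2$ be even with $m(\dim Z_1)^2\leq2^n$. Put
\[
S=S(W),\qquad S'=S(W+Z_1+Z_2),\qquad T=S\bigl(W+(Z_1\setminus\{0\})+(Z_2\setminus\{0\})\bigr).
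\]
There are real functions $\xi,\eta$ supported in $S'$ with the following properties.
\begin{enumerate}
\item[(a)] On $S$, $\xi=\eta\in\{\pm1\}$. On $T$, $(k-1)\xi=-(l-1)\eta\in\{\pm1\}$. Elsewhere $\xi\circ\eta=0$.
\item[(b)] $\ip{\xi,\eta}=0$.
\item[(c)] $\norm{\xi}_\infty\leq4K_n|S|^{1/2}$, and $\norm{\eta}_r\leq2K_nk^4\,2^{-m(1/r-1/2)}|S|^{1/2}$ for $1\leq r\leq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W_1=W+(Z_1\setminus\{0\})$. Take $\phi$ and $h=h_1$ from Lemma~\ref{moves}(a), applied to $W$ and $Z_1$. Take $\psi$ and $h=h_2$ from Lemma~\ref{moves}(b), applied to $W_1$ and $Z_2$. Define
\[
\xi=\frac{h_1\circ\phi+\psi}{k-1},\qquad\eta=\phi+\frac{h_2\circ\psi}{l-1}.
\]
These functions are supported on the disjoint sets $S$, $S(W_1)$ and $T$, where the pair $(\xi,\eta)$ equals
\[
(\phi,\phi),\qquad\Bigl(\frac{\psi-\phi}{k-1},\ \phi+\psi\Bigr),\qquad\Bigl(\frac{\psi}{k-1},\ \frac{-\psi}{l-1}\Bigr)
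\]
respectively. This gives (a). Part (b) follows since $|T|=(k-1)(l-1)|S|$. Part (c) follows from Lemma~\ref{moves}, since $|S(W_1)|=(k-1)|S|$ and $l\leq k$.
\end{proof}

\subsection{Disjoint Supports}

\begin{theorem}\label{pair}
Let $\Gamma=G\times G$. There are $x\in C_r^*(\Gamma)$ and $y\in\bigcap_{1\leq r<2}L^r(\cL\Gamma)$ such that
\[
x(g)y(g)=0\ \text{ for every } g\in\Gamma,\qquad\text{but}\qquad\ip{x,y}\neq0 .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: a coarser sequence of boxes.} Let $\kappa_n$ be the power of $2$ in $[n^2,2n^2)$, and let $m_n=2n^3$. Choose $n_0$ so that $\kappa_n>8$ and $m_n(\kappa_n+8)^2\leq2^n$ for $n\geq n_0$. For such $n$, the number of bits in each phase of stage $n$ is a multiple of $2\kappa_n$. Starting at stage $n_0$, adjoin the bits in blocks of $2\kappa_n$. In this proof, $S_0\subseteq S_1\subseteq\cdots$ denotes the resulting sequence of boxes. Stage $n$ has at least one step and at most $8d_n$ steps.

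If the step from $S_j$ to $S_{j+1}$ belongs to stage $n$, divide its bits into two sets, spanning spaces of cardinalities
\[
(k_j,l_j)=\begin{cases}(2^{\kappa_n+8},2^{\kappa_n-8})&\text{for the first step of the stage,}\\(2^{\kappa_n},2^{\kappa_n})&\text{for the other steps.}\end{cases}
\]
Lemma~\ref{link}, with $m=m_n$, gives functions $\xi_j,\eta_j$ and a box $T_{j+1}\subseteq S_{j+1}\setminus S_j$. Choose a sign $\sigma_{j+1}$ on $T_{j+1}$ with $\norm{\sigma_{j+1}}_\infty\leq K_n|S_{j+1}|^{1/2}$. Put $T_0=S_0$ and choose $\sigma_0$ likewise.

Let $s_j=\prod_{i<j}(k_i-1)^{-1}$ and $t_j=\prod_{i<j}(l_i-1)^{-1}$. Define functions on $\Gamma$ by
\begin{align*}
X_{2j}&=s_j^2\,\xi_j\otimes\sigma_j,& X_{2j+1}&=s_js_{j+1}\,\sigma_{j+1}\otimes\xi_j,\\
Y_{2j}&=t_j^2\,\eta_j\otimes\sigma_j,& Y_{2j+1}&=t_jt_{j+1}\,\sigma_{j+1}\otimes\eta_j .
\end{align*}

\emph{Step 2: convergence.} Let $j$ be a step of stage $n$. We write $\lesssim$ for inequality up to a constant independent of $j$ and $n$. We have $|S_{i+1}|=k_il_i|S_i|$ and $\sum_ik_i^{-1}\leq\sum_il_i^{-1}<\infty$. Therefore
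\begin{equation}\label{weights}
s_j|S_j|^{1/2}\lesssim\prod_{i<j}(l_i/k_i)^{1/2}\lesssim2^{-8n},\qquad
t_j|S_j|^{1/2}\lesssim\prod_{i<j}(k_i/l_i)^{1/2}\lesssim2^{8n},
\end{equation}
and the same bounds hold with $j+1$ in place of $j$. Since $K_n\lesssim2^{6n}$, Lemma~\ref{link}(c) gives, for $i\in\{2j,2j+1\}$,
\[
\norm{X_i}_\infty\lesssim2^{-4n},\qquad\norm{Y_i}_r\lesssim2^{28n+8n^2-2n^3(1/r-1/2)}.
\]
The number of steps in stage $n$ is $\lesssim4^n$. Hence $x=\sum_iX_i$ converges in $C_r^*(\Gamma)$, and $Y=\sum_iY_i$ converges in $L^r(\cL\Gamma)$ for every $1\leq r<2$.

\emph{Step 3: cancellation.} The functions $X_i$ and $Y_i$ are supported in the set $R_i$, where
\[
R_{2j}=S_{j+1}\times T_j,\qquad R_{2j+1}=T_{j+1}\times S_{j+1}.
\]
Since $T_j\subseteq S_j$, and $T_i\cap S_j=\emptyset$ for $i>j$, the sets $R_i$ and $R_{i'}$ are disjoint when $|i-i'|>1$. Moreover,
\[
R_{2j}\cap R_{2j+1}=T_{j+1}\times T_j,\qquad R_{2j+1}\cap R_{2j+2}=T_{j+1}\times T_{j+1}.
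\]
By Lemma~\ref{link}(a) and the definition of $s_j$ and $t_j$, at each point of $R_i\cap R_{i+1}$ we have
\[
(X_i,Y_i)=(s\sigma,-t\sigma),\qquad(X_{i+1},Y_{i+1})=(s\sigma',t\sigma')
\]
for some $\sigma,\sigma'\in\{\pm1\}$. Here $(s,t)=(s_js_{j+1},t_jt_{j+1})$ if $i=2j$, and $(s,t)=(s_{j+1}^2,t_{j+1}^2)$ if $i=2j+1$.

This has two consequences. First, $X_i\circ Y_{i+1}+X_{i+1}\circ Y_i=0$. Also $\ip{X_i,Y_i}=0$ by Lemma~\ref{link}(b). So $\ip{\sum_{i\leq L}X_i,\sum_{i\leq L}Y_i}=0$ for every $L$, and by Step~2,
\begin{equation}\label{orth}
\ip{x,Y}=0 .
\end{equation}
Second, on $R_i\cap R_{i+1}$ we have $x\circ Y=st(\sigma+\sigma')(\sigma'-\sigma)=0$. Each remaining point lies in at most one $R_i$. By Lemma~\ref{link}(a), $x\circ Y$ is strictly positive on the set
\[
\Omega=(S_0\times S_0)\ \cup\ \bigcup_{j\geq1}\Omega_j,\qquad
\Omega_j=\bigl((S_j\setminus T_j)\times T_j\bigr)\cup\bigl(T_{j+1}\times(S_j\setminus T_j)\bigr),
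\]
and vanishes outside it.

\emph{Step 4: a correction in $L^2$.} On the two parts of $\Omega_j$, the values of $Y$ have modulus $t_j^2$ and $t_jt_{j+1}$ respectively. Also $|S_j\setminus T_j|\leq2|S_j|/l_{j-1}$. By \eqref{weights},
\[
\sum_{g\in\Omega_j}Y(g)^2\lesssim2^{32n}/l_{j-1}\lesssim2^{32n-(n-1)^2}.
\]
These bounds are summable over $j$, so $1_\Omega\circ Y\in\ell^2(\Gamma)=L^2(\cL\Gamma)$. Put $y=Y-1_\Omega\circ Y$. Then $y\in L^r(\cL\Gamma)$ for all $1\leq r<2$, and $x\circ y=0$. By \eqref{orth} and Parseval's identity,
\[
\ip{x,y}=-\sum_{g\in\Omega}x(g)Y(g)<0 .\qedhere
\]
\end{proof}

\subsection{Bimodules}

For a Cartan MASA $\D$ in a von Neumann algebra $\M$ with a faithful normal tracial state, every closed $\D$-bimodule in $L^2(\M)$ is the closed span of the normalizers it contains; see \cite[Theorem~1.4.7]{CPZ} and its proof. Also, a bimodule which is closed in $\M$ for an $L^p$-norm with $p\leq2$ is $L^2$-closed, so Theorem~\ref{cpz} applies to it. Neither statement extends to any other exponent.

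\begin{theorem}\label{noSTB}
Let $\Gamma=G\times G$ act freely and ergodically on a standard probability space $(X,\mu)$, preserving the measure; for example, take a Bernoulli action. Let $\D=L^\infty(X,\mu)$, a Cartan MASA in the II$_1$ factor $\M=\D\rtimes\Gamma$.
\begin{enumerate}
\item[(a)] There is a $\D$-bimodule $\cS\subseteq\M$ which is closed in $\M$ for the $L^p$-norm for every $p>2$, but $\cS\neq\bimod(\supp(\cS))$.
\item[(b)] For every $p\in[1,\infty)$ with $p\neq2$, the space $L^p(\M)$ contains a closed $\D$-bimodule which is not the closed span of the normalizers it contains.
\item[(c)] For the same $p$, the space $L^p(\M)$ fails the compact approximation property.
\end{enumerate}
\end{theorem}

\begin{proof}
We regard $L^p(\cL\Gamma)$ as a subspace of $L^p(\M)$, and let $x,y$ be as in Theorem~\ref{pair}. For $d\in\D$, $g\in\Gamma$ and $f\in L^1(\cL\Gamma)$,
\begin{equation}\label{coef}
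\ip{dg,f}=\tau(d)\overline{f(g)}.
\end{equation}

(a) Let
\[
\cS=\{T\in\M:\ip{d_1Td_2,y}=0\text{ for all }d_1,d_2\in\D\}.
\]
This is a $\D$-bimodule. It is $L^p$-closed for $p>2$, because $y\in L^{p'}(\M)$. By \eqref{coef}, it contains every $g\in\Gamma$ with $x(g)\neq0$. Thus $x$ lies in the $L^2$-closure of $\cS$, that is, $x\in\bimod(\supp(\cS))$. But $\ip{x,y}\neq0$, so $x\notin\cS$.

(b) Put $(f,f')=(x,y)$ if $p>2$, and $(f,f')=(y,x)$ if $p<2$. Then $f\in L^p(\M)$ and $f'\in L^{p'}(\M)$. Let $E_\D$ be the conditional expectation onto $\D$, and let
\[
\mathcal E=\{T\in L^p(\M):E_\D(Tg^{-1})=0\text{ whenever }f(g)=0\}.
\]
This is a closed $\D$-bimodule containing $f$. Because the action is free, a normalizer has the form $v=\sum_gd_gg$, where the $d_g\in\D$ are uniformly bounded and have disjoint supports. This series converges in $L^p(\M)$. If $v\in\mathcal E$, then $d_g=0$ whenever $f'(g)\neq0$, so $\ip{v,f'}=0$ by \eqref{coef}. Since $\ip{f,f'}\neq0$, the element $f$ is not in the closed span of the normalizers in $\mathcal E$.

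(c) The conditional expectation onto $\cL(G\times\{1\})$ shows that $L^p(\cL G)$ is complemented in $L^p(\M)$. Apply Theorem~\ref{noAP}.
\end{proof}

\begin{remark}
Since $y\in L^1(\M)$, the bimodule in part (a) is also $\sigma$-weakly closed, so the conclusion of \cite[Conjecture~2.1.5]{CPZ} fails for it as well. Our arguments depend on the matrix algebras of unbounded size in $\R$. They do not determine, for a given Cartan MASA or a given lattice such as $SL_n(\bbZ)$, the set of exponents for which the spectral theorem or the approximation property holds.
\end{remark}

\end{document}
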